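\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\SL}{SL}
\newcommand{\csfol}{\cs_{\mathrm{fol}}}
\newcommand{\csfin}{\cs_{\mathrm{fin}}}
\newcommand{\sv}[1]{\|#1\|}
\newcommand{\isv}[1]{\|#1\|_{\Z}}
\newcommand{\stisv}[1]{\|#1\|_{\Z}^{\infty}}
\newcommand{\ifsv}[1]{\left\bracevert\!#1\!\right\bracevert}
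\newcommand{\lone}[1]{\|#1\|_1}

\title[Foliated versus stable integral simplicial volume]%
      {Integral foliated versus stable integral\\ simplicial volume of aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Stable integral simplicial volume is the variant of integral foliated
  simplicial volume in which only finite parameter spaces are allowed.
  L\"oh and Pagliantini asked whether the two invariants can differ for
  aspherical manifolds with residually finite fundamental group. We show
  that they can, and that their ratio is unbounded in every dimension at
  least~$17$. The proof turns the cosystole of a cohomology class into
  the growth rate of simplicial volumes along a sequence of fibre
  bundles. Finite parameter spaces are then separated from general ones
  by means of the Heisenberg group and Selberg's spectral gap.
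\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Simplicial volume can be approximated with integral coefficients in two
ways: through finite coverings, or through arbitrary probability measure
preserving actions of the fundamental group. The results are the stable
integral simplicial volume~$\stisv M$ and the integral foliated
simplicial volume~$\ifsv M$. Every oriented closed connected
manifold~$M$ satisfies~\cite{LP}
\[ \sv M \leq \ifsv M \leq \stisv M .
\]

The middle term bounds the $L^2$-Betti numbers~\cite{schmidt}, and the
right hand term bounds the growth of homology and torsion in finite
coverings~\cite{FLPS}. The first inequality is strict for hyperbolic
manifolds of dimension at least~$4$~\cite{FLPS}. L\"oh and
Pagliantini~\cite[Question~1.7]{LP} asked whether the second one can be
strict if $M$ is aspherical and $\pi_1(M)$ is residually finite; see
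also~\cite[Question~1.3]{FLPS}. This is the top-dimensional counterpart
of the comparison between cost and rank gradient~\cite{AN}. The known
results all give equality: for surfaces~\cite{LP}, for aspherical
$3$-manifolds~\cite{FLPS,FLMQ}, for fundamental groups with
property~$\mathrm{EMD}^*$~\cite{FLPS}, and in the presence of amenable
covers of small multiplicity~\cite{LMS}.

We answer the question by showing that the two invariants are not even
comparable up to a multiplicative constant:

\begin{thm}[integral foliated versus stable integral simplicial volume]
  \label{mainthm}
  For every $n \geq 17$ there is a sequence~$(M_k)_{k \geq 1}$ of
  oriented closed connected aspherical $n$-manifolds with residually
  finite fundamental groups such that
  \[ \lim_{k \to \infty} \frac{\ifsv{M_k}}{k^3} = 0
     \qquad\text{and}\qquad
     \inf_{k \geq 1} \frac{\stisv{M_k}}{k^3} > 0 .
  \]
\end{thm}

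In dynamical terms, the profinite completion can be an arbitrarily bad
parameter space, even when the action on it is free:

\begin{cor}[the profinite completion is not optimal]\label{cor:profinite}
  For all $n \geq 17$ and $C>0$ there is an oriented closed connected
  aspherical $n$-manifold~$M$ with residually finite fundamental
  group~$\Gamma$ and
  \[ \ifsv M^{\widehat\Gamma} = \stisv M > C \cdot \ifsv M \geq C \cdot \sv M .
  \]
\end{cor}

Exact values of these invariants are rarely available in high
dimensions. The proof of Theorem~\ref{mainthm} therefore has two steps:
we first separate finite from general parameter spaces for a simpler,
cellular, invariant, and we then make this invariant the leading term of
the simplicial volumes of a sequence of manifolds.

The cellular invariant is attached to a map~$\beta$ from a finite
complex~$K$ to the torus~$T^r = \R^r/\Z^r$. It is the least
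$\ell^1$-norm of a parametrised cocycle that represents the pull-back
of the generator of~$H^r_c(\R^r)$ (Definition~\ref{def:cs}). We write
$\csfol(K,\beta)$ for the infimum over all parameter spaces and
$\csfin(K,\beta)$ for the infimum over the finite ones.

\begin{thm}[a gap between parametrised cosystoles]\label{thm:gap}
  There are a finite connected aspherical CW-complex~$K$ of
  dimension~$5$ with residually finite fundamental group and a
  map~$\beta \colon K \longrightarrow T^3$ such that
  \[ \csfol(K,\beta) = 0 \qquad\text{and}\qquad \csfin(K,\beta) > 0 .
  \]
\end{thm}

The vanishing comes from the distortion of the centre of the Heisenberg
group. To exploit this distortion, a parameter space needs an angle
coordinate for the centre that is almost invariant under a commuting
free group. We attach two congruence subgroups of~$\SL_3(\Z)$ that rule
out such a coordinate in every finite action. Cosystoles with
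coefficients in function spaces were used before by Gohla and
Thom~\cite{GT} to show that certain actions cannot be approximated by
finite ones. The role of the spectral gap is related to the rigidity
results for profinite actions of Ab\'ert and Elek~\cite{AE}.

The second step works for every complex:

\begin{thm}[from cosystoles to simplicial volumes]\label{thm:realise}
  Let $K$ be a finite connected aspherical CW-complex of
  dimension~$d \geq 2$ with residually finite fundamental group, let
  $\beta \colon K \longrightarrow T^r$ be a map with $1 \leq r \leq d$,
  and let $n \geq 2d+2r+1$. Then there are a constant~$C>0$ and oriented
  closed connected aspherical $n$-manifolds~$(M_k)_{k\geq 1}$ with
  residually finite fundamental groups such that
  \[ \limsup_{k\to\infty} \frac{\ifsv{M_k}}{k^r} \leq C \cdot \csfol(K,\beta)
     \quad\text{and}\quad
     \inf_{k \geq 1} \frac{\stisv{M_k}}{k^r} \geq \frac1C \cdot \csfin(K,\beta).
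  \]
\end{thm}

The manifolds~$M_k$ are bundles over a fixed base whose fibre is a
product of $r$~surfaces, and whose monodromy is given by $k$-th powers
of pseudo-Anosov maps. For $r=1$ and the circle as base, this is the
familiar linear growth of the simplicial volume of mapping
tori~\cite{BF}. The base is obtained from~$K$ by relative strict
hyperbolisation~\cite{CD,DJW,belegradek}, and residual finiteness is
preserved by a theorem of Lafont and Ruffoni~\cite{LR}. Avramidi, Okun,
and Schreve~\cite{AOS} used a similar procedure to transport homology
growth from complexes to manifolds.

Our method produces large ratios, but it does not produce manifolds with
$\ifsv M = 0$, and it says nothing about low dimensions:

\begin{question}
  Does $\ifsv M = 0$ imply $\stisv M = 0$ for oriented closed connected
  aspherical manifolds~$M$ with residually finite fundamental group?
  Can the two invariants differ for such manifolds in dimension~$4$?
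\end{question}

\subsection*{Organisation of this article}
Section~\ref{sec:cs} fixes notation and introduces parametrised
cosystoles. Theorem~\ref{thm:gap} is proved in Section~\ref{sec:gap}.
In Section~\ref{sec:base} we construct the base manifold, and in
Section~\ref{sec:bundles} we estimate the simplicial volumes of the
bundles. Section~\ref{sec:proofs} assembles the proofs of
Theorem~\ref{thm:realise}, Theorem~\ref{mainthm}, and
Corollary~\ref{cor:profinite}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Simplicial volumes and parametrised cosystoles}\label{sec:cs}

All invariants in this article are norms of classes with twisted
coefficients. We begin with these norms.

\subsection{Norms on twisted homology and cohomology}

Let $Z$ be a connected CW-complex with fundamental group~$\Gamma$. A
\emph{normed module} is a $\Z\Gamma$-module with a $\Gamma$-invariant
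group norm; we pass between left and right modules by inversion. Chains
with coefficients in a normed module carry an $\ell^1$-norm
$\lone{\cdot}$, and so do cellular cochains if $Z$ is finite. For a
homology class~$\alpha$, we write $\lone\alpha$ for the infimum of the
norms of its \emph{singular} representatives. For a homology or
cohomology class~$\alpha$ of a finite complex, we write $|\alpha|$ for
the infimum of the norms of its \emph{cellular} representatives.

A $\Gamma$-set~$\Omega$ defines a covering space
$Z_\Omega := \Omega \times_\Gamma \widetilde Z$ and a normed
module~$\Z[\Omega]$. Chains with coefficients in~$\Z[\Omega]$ are
integral chains on~$Z_\Omega$. If $Z$ is finite, cellular cochains with
these coefficients are finitely supported cochains on~$Z_\Omega$.

A \emph{standard $\Gamma$-space} is a standard Borel probability
space~$X$ with a measure preserving $\Gamma$-action. We equip
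$L^\infty(X,\Z)$ with the $L^1$-norm. Non-empty finite $\Gamma$-sets
always carry the normalised counting measure.

\begin{defi}[simplicial volumes~\cite{schmidt,LP}]
  Let $M$ be an oriented closed connected $n$-manifold with fundamental
  group~$\Gamma$.
  \begin{itemize}
    \item For a standard $\Gamma$-space~$X$, let $\ifsv M^X$ be the
      singular norm of the image of~$[M]$
      in~$H_n(M;L^\infty(X,\Z))$. The \emph{integral foliated simplicial
      volume} is $\ifsv M := \inf_X \ifsv M^X$.
    \item Let $\isv M$ be the singular norm of~$[M] \in H_n(M;\Z)$. The
      \emph{stable integral simplicial volume}~$\stisv M$ is the infimum
      of~$\isv{M'}/\deg(M' \to M)$ over all finite connected
      coverings~$M' \longrightarrow M$.
  \end{itemize}
\end{defi}

Lifting cycles shows that $\isv{M'}/\deg(M' \to M)$ does not increase
when $M'$ is replaced by a further finite covering. So any cofinal
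family of coverings computes~$\stisv M$.

\begin{lem}[uniform bounds]\label{lem:uniform}
  The following estimates hold with constants~$C$ that depend neither on
  the normed coefficient module nor on the class~$\alpha$.
  \begin{enumerate}
    \item If $f \colon Z' \longrightarrow Z$ is a map of finite connected
      CW-complexes, then $|f^*\alpha| \leq C \cdot |\alpha|$ for all
      cohomology classes~$\alpha$ of~$Z$.
    \item If $N$ is an oriented closed connected triangulated manifold,
      then all cohomology classes~$\alpha$ of~$N$ satisfy
      \[ |\alpha| \leq C \cdot |\alpha \cap [N]|
         \qquad\text{and}\qquad
         \lone{\alpha \cap [N]} \leq C \cdot |\alpha| .
      \]
  \end{enumerate}
  The same constants work for all finite coverings of~$Z$ and~$N$, with
  the lifted cell structures and the lifts of~$f$.
\end{lem}

\begin{proof}
  A linear map from a finitely generated free $\Z\Gamma$-module to a free
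  one is given by a matrix with finitely many non-zero entries. The sum
  of the $\ell^1$-norms of these entries bounds the induced map for every
  normed module. We apply this to a cellular approximation of~$f$, to the
  Poincar\'e duality chain equivalence and its inverse, and to the
  inclusion of simplicial into singular chains. For the last claim, we
  replace a module on the covering by the induced module on the base,
  equipped with the $\ell^1$-norm.
\end{proof}

\subsection{Parametrised cosystoles}

Let $\theta$ be a generator of
$H^r(T^r;\Z[\Z^r]) = H^r_c(\R^r) \cong \Z$; we call it the \emph{Thom
class}.

\begin{defi}[parametrised cosystole]\label{def:cs}
  Let $Z$ be a finite connected CW-complex with fundamental
  group~$\Gamma$, let $\beta \colon Z \longrightarrow T^r$ be a map, and
  let $X$ be a standard $\Gamma$-space. The group~$\Gamma$ acts on~$\Z^r$
  by translations through~$\beta_*$. We equip
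  \[ A^X_\beta := L^\infty(X,\Z) \otimes \Z[\Z^r]
  \]
  with the diagonal action and the norm
  $\|\sum_p f_p \otimes p\| := \sum_p \int_X |f_p|$. Let
  $\theta^X_\beta \in H^r(Z;A^X_\beta)$ be the image of~$\beta^*\theta$
  under the inclusion of the constant functions, and let
  \[ \cs(Z,\beta)^X := |\theta^X_\beta| .
  \]
  The infimum over all standard $\Gamma$-spaces is~$\csfol(Z,\beta)$, and
  the infimum over all non-empty finite $\Gamma$-sets
  is~$\csfin(Z,\beta)$.
\end{defi}

\begin{rem}[monotonicity]\label{rem:mono}
  For a map $f \colon Z' \longrightarrow Z$, Lemma~\ref{lem:uniform}
  gives $\cs(Z',\beta\circ f)^X \leq C \cdot \cs(Z,\beta)^X$ with $C$
  independent of~$X$. A measure preserving equivariant
  map~$X \longrightarrow X'$ induces an isometric embedding of
  coefficients, and so $\cs(Z,\beta)^X \leq \cs(Z,\beta)^{X'}$.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
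\section{A gap between parametrised cosystoles}\label{sec:gap}

In this section we prove Theorem~\ref{thm:gap}. It is the combination of
Propositions~\ref{prop:rf}, \ref{prop:fol}, and~\ref{prop:fin}.

\subsection{The complex}

Let $\Lambda < \SL_3(\Z)$ and $E < \SL_2(\Z)$ be the principal congruence
subgroups of level~$3$; we view $E$ as the upper left block in~$\Lambda$.
The group~$\Lambda$ is torsion-free and has a finite classifying space
of dimension at most~$5$~\cite{BS}. The quotient~$\Hyp^2/E$ is a sphere
with four punctures. Hence $E$ is free of rank~$3$ and has a basis that
contains the matrix
$\left(\begin{smallmatrix} 1&3\\0&1\end{smallmatrix}\right)$. We fix such
a basis.

\begin{setup}\label{set:group}
  Let $H$ be the integral Heisenberg group, with generators $a$, $b$ and
  central element~$z = [a,b]$. Let $F$ be the free group
  on~$h,s_0,s_0',s_1,s_1'$, and let
  \[ P_0 := H \times F, \qquad P := P_0 \times \langle t\rangle,
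  \]
  where $t$ has infinite order. We put
  \[ h_0 := h, \qquad h_1 := z h, \qquad
     S_i := \{h_i,s_i,s_i'\}, \qquad E_i := \langle S_i\rangle < P_0
  \]
  for $i \in \{0,1\}$. Projecting to~$F$ shows that $E_i$ is free
  on~$S_i$. We identify $S_i$ with the fixed basis of~$E$ so that $h_i$
  corresponds to
  $\left(\begin{smallmatrix} 1&3\\0&1\end{smallmatrix}\right)$, and we
  define
  \[ G := \Lambda *_{E_0} P *_{E_1} \Lambda .
  \]

  Let $Q$ be the Heisenberg nilmanifold, with a triangulation and with its
  circle bundle projection~$\beta_Q \colon Q \longrightarrow T^2$. Let
  $K_0$ be the product of~$Q$ with a wedge of five circles, so that
  $\pi_1(K_0) = P_0$, and let $\beta_0 \colon K_0 \longrightarrow T^2$ be
  induced by~$\beta_Q$. We give $S^1 = \R/\Z$ one vertex~$0$ and one edge.
  The complex~$K$ is obtained from~$K_0 \times S^1$ by joining two copies
  of the classifying space of~$\Lambda$ to~$K_0 \times\{0\}$ with
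  cylinders over graphs that realise the two amalgamations. Then $K$ is a
  finite aspherical complex of dimension~$5$ with fundamental group~$G$.

  Since $(\beta_0)_*$ vanishes on~$E_0$ and~$E_1$, the map
  $\beta_0 \times \id_{S^1}$ extends to a
  map~$\beta \colon K \longrightarrow T^2 \times S^1$ that sends the
  attached parts into~$T^2 \times \{0\}$.
\end{setup}

\begin{prop}[residual finiteness]\label{prop:rf}
  The group~$G$ is residually finite.
\end{prop}

\begin{proof}
  Let $U := H \times \langle t\rangle$. Then $P$ is the amalgam of
  $U \times E_0$ and~$U \times E_1$ over
  $U \times \langle h_0\rangle = U \times \langle h_1\rangle$. So $G$ is
  the fundamental group of a segment of groups with vertex groups
  $\Lambda$, $U \times E_0$, $U \times E_1$, and~$\Lambda$.

  For $q \geq 1$ we reduce $\Lambda$ and $E_i \cong E$ modulo~$3q$, and
  we map $U$ onto the product of the Heisenberg group over~$\Z/q$
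  with~$\Z/q$. Let $U(q)$ be the kernel of the latter map. At adjacent
  vertices, the kernels of these reductions meet the edge group in the
  same subgroup. This is clear for the outer edges. For the middle edge,
  the two subgroups are $U(q) \times \langle h_0^q\rangle$ and
  $U(q) \times \langle h_1^q\rangle$, and they agree
  because~$z^q \in U(q)$. We thus obtain a homomorphism from~$G$ to the
  fundamental group~$G_q$ of a segment of finite groups. The group~$G_q$
  is virtually free, and hence residually finite.

  Each edge group is cut out of its two vertex groups by prescribing
  some matrix entries; for instance, $\langle h_i\rangle$ consists of the
  elements of~$E_i$ whose lower left entry is zero. Therefore an element
  of a vertex group that is non-trivial, or that lies outside an edge
  group, keeps this property for all large~$q$. So a given non-trivial
  reduced word remains non-trivial and reduced in~$G_q$ for large~$q$.
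\end{proof}

\subsection{General parameter spaces}

\begin{prop}[vanishing]\label{prop:fol}
  We have $\csfol(K,\beta) = 0$.
\end{prop}

\begin{proof}
  We first consider~$Q$. For $\ell \geq 1$, let
  $X_\ell := H/\langle a^\ell,b^\ell,z^{\ell^2}\rangle$; this set has
  $\ell^4$~elements. The covering of~$Q$ associated
  with~$X_\ell \times \Z^2$ has $\ell^2$~components, each with
  fundamental group~$\langle z^{\ell^2}\rangle$. The Poincar\'e dual of
  the Thom class is represented by the preimage of a point of~$\R^2$.
  This preimage consists of one circle in each component, and the circle
  generates the fundamental group. Since $z^{\ell^2} = [a^\ell,b^\ell]$,
  each of these circles is homotopic to an edge loop of length~$O(\ell)$.
  By Lemma~\ref{lem:uniform},
  \[ \cs(Q,\beta_Q)^{X_\ell} = O(\ell^2 \cdot \ell/\ell^4) = O(1/\ell).
  \]
  We let $F$ act trivially on~$X_\ell$. Then Remark~\ref{rem:mono} gives
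  $\cs(K_0,\beta_0)^{X_\ell} = O(1/\ell)$.

  Let $X$ be the standard $G$-space coinduced from the
  $P_0$-set~$X_\ell$: it consists of all $P_0$-equivariant
  maps~$G \longrightarrow X_\ell$, and it carries the product measure and
  the action of~$G$ by right translation of the argument. Evaluation at
  the neutral element is a measure preserving
  $P_0$-map~$X \longrightarrow X_\ell$. So
  $\cs(K_0,\beta_0)^X = O(1/\ell)$.

  Finally, let $K_1 \subset K$ be the union of~$K_0 \times\{0\}$ and the
  attached parts. The remaining cells of~$K$ are the products of the
  cells of~$K_0$ with the edge of~$S^1$. Hence there is an isometric
  isomorphism of cochain complexes
  \[ C^{*}(K_0;A^X_\beta) \cong C^{*+1}(K,K_1;A^X_\beta).
  \]
  The inclusion $\Z^2 \times\{0\} \subset \Z^3$ makes $A^X_{\beta_0}$ a
  $P_0$-submodule of~$A^X_\beta$. The Thom class of~$T^3$ is the product
  of those of~$T^2$ and~$S^1$, and $\beta(K_1) \subset T^2\times\{0\}$.
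  So the isomorphism takes cocycles representing~$\theta^X_{\beta_0}$ to
  cocycles on~$K$ representing~$\pm\theta^X_\beta$. Therefore
  $\cs(K,\beta)^X \leq \cs(K_0,\beta_0)^X = O(1/\ell)$.
\end{proof}

\subsection{Finite parameter spaces}

Let $X$ be a finite $G$-set and let $f \colon X \longrightarrow \R$. For
a subgroup~$U < G$, we write $\av_U f$ for the function obtained by
averaging~$f$ over the $U$-orbits. For $g \in G$ we put
$\av_g := \av_{\langle g\rangle}$ and $\nabla_g f := f \circ g - f$. The
two copies of~$\Lambda$ enter the argument only through the following
fact.

\begin{lem}[Poincar\'e inequality]\label{lem:poincare}
  There is a constant~$\kappa$ such that all finite $G$-sets~$X$, all
  $f \colon X \longrightarrow \R$, and both $i \in \{0,1\}$ satisfy
  \[ \av_{E_i} \bigl|f - \av_{E_i} f\bigr|
     \leq \kappa \cdot \sum_{s \in S_i} \av_{E_i} |\nabla_s f| .
  \]
\end{lem}

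\begin{proof}
  Every finite index subgroup of~$\SL_3(\Z)$ contains a principal
  congruence subgroup~\cite{BLS,mennicke}. So the action of~$E_i \cong E$
  on~$X$ factors through a congruence quotient of~$E$. By Selberg's
  theorem~\cite{selberg}, the Cayley graphs of these quotients with
  respect to a fixed generating set have Cheeger constants bounded away
  from zero~\cite[Chapter~4]{lubotzky}. We lift~$f$ from an orbit to such
  a Cayley graph and integrate the isoperimetric inequality over the
  level sets of~$f$. This gives the inequality with a median in place of
  the mean. Passing to the mean loses at most a factor~$2$.
\end{proof}

\begin{prop}[uniform lower bound]\label{prop:fin}
  We have $\csfin(K,\beta) > 0$.
\end{prop}

\begin{proof}
  Let $X$ be a non-empty finite $G$-set, and let $S := S_0 \cup S_1$.

  \emph{Step~1: Reduction to a system of inequalities.}
  Let $K'$ be the presentation complex with generators $a$, $b$, $z$, and
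  $s \in S$ and with relators
  \[ [a,b]z^{-1}, \qquad [a,z], \qquad [a,s], \qquad [z,s] \qquad (s \in S).
  \]
  These relations hold in~$P_0$, and so there is a corresponding
  map~$K' \times S^1 \longrightarrow K$. By Remark~\ref{rem:mono}, it
  suffices to bound from below the norm of the cocycles on~$K' \times S^1$
  that represent the pull-back of~$\theta^X_\beta$.

  We restrict such a cocycle to the products of $2$-cells with the edge
  of~$S^1$ and sum its coefficients over the $\langle t\rangle$-orbits
  in~$X \times \Z^3$. This does not increase the norm. As $t$ commutes
  with~$P_0$, these orbits form the $P_0$-set $\Omega := X \times \Z^2$,
  and coboundaries are taken to coboundaries. The result is a cochain
  \[ \varepsilon = \vartheta + \delta w
  \]
  on~$K'_\Omega$. Here $w$ is a finitely supported integral $1$-cochain,
  and $\vartheta$ is~$1$ on the lifts of the first $2$-cell that are
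  based in~$X \times\{0\}$ and is~$0$ on all other cells.

  We write $w_g(\omega)$ for the value of~$w$ on the edge from~$\omega$
  to~$g\omega$, and $e(\omega)$ for the sum of the absolute values
  of~$\varepsilon$ on the $2$-cells based at~$\omega$. The commutation
  relators give
  \begin{equation}\label{eq:squares}
    |\nabla_a w_g - \nabla_g w_a| \leq e \quad (g \in S \cup\{z\}),
    \qquad
    \sum_{s \in S} |\nabla_z w_s - \nabla_s w_z| \leq e .
  \end{equation}
  From now on, $(x,p) \in X \times \Z^2$ denotes the
  point~$a^{p_1}b^{p_2}\cdot(x,0)$ of~$\Omega$. In these coordinates,
  $\langle z\rangle \times F$ acts only on~$x$, the element~$a$ only
  increases~$p_1$ by~$1$, and the $H$-orbits are the
  sets~$\langle z\rangle x \times \Z^2$. We put
  \[ \bar e(x) := \sum_{p \in \Z^2} e(x,p), \qquad
     \mu := \frac1{|X|}\sum_{x \in X} \bar e(x).
  \]
  Our goal is a positive lower bound for~$\mu$ that does not depend
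  on~$X$.

  When we sum the values of~$\varepsilon$ on the lifts of the first
  $2$-cell over an $H$-orbit, the contributions of~$w_a$ and~$w_b$ cancel.
  After changing the sign of~$w$ if necessary, we obtain
  \begin{equation}\label{eq:flux}
    \Bigl| 1 - \sum_{p} \av_z w_z(x,p) \Bigr| \leq \av_z \bar e(x).
  \end{equation}

  Next, we replace each~$w_g$ by~$w_g + \nabla_g \xi$, where
  $\xi := \sum_{l \geq 0} w_a \circ a^l$. This changes neither
  \eqref{eq:squares} nor~$\av_z w_z$. The new functions are still
  integer-valued and vanish for large~$p_1$, and now $w_a = 0$. Summing
  the first inequality in~\eqref{eq:squares} along the $a$-direction
  gives
  \begin{equation}\label{eq:small}
    |w_g(x,p)| \leq \bar e(x) \qquad (g \in S \cup\{z\}).
  \end{equation}

  \emph{Step~2: Using the spectral gap.}
  Let $D_i := \langle z\rangle \times E_i$. We claim that there are
  functions $\alpha_i,\eta_i \colon \Omega \longrightarrow \R$ with
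  \begin{equation}\label{eq:decomp}
    \begin{gathered}
      w_z - \av_{E_i} w_z = \eta_i - \nabla_z \alpha_i, \\
      \av_{D_i}|\eta_i| \leq 7\kappa \cdot \av_{D_i} e,
      \qquad
      \av_{D_i}|\alpha_i| \leq 7\kappa \cdot \av_{D_i} \bar e .
    \end{gathered}
  \end{equation}
  We construct them separately on each $D_i$-orbit in~$\Omega$. On such
  an orbit, let $d$ and~$d'$ be the means of~$\bar e$ and~$e$, and let
  $f := w_z - \av_{E_i} w_z$. We write
  $\Sigma_j f := \sum_{l=0}^{j-1} f \circ z^l$. For $s \in S_i$ we have
  \[ \nabla_s \Sigma_j w_z
     = w_s \circ z^j - w_s - \Sigma_j(\nabla_z w_s - \nabla_s w_z).
  \]
  Lemma~\ref{lem:poincare}, together with \eqref{eq:squares}
  and~\eqref{eq:small}, therefore shows that
  \begin{equation}\label{eq:sums}
    \av_{D_i} |\Sigma_j f| \leq \kappa \cdot (6d + j d')
    \qquad\text{for all $j \geq 0$.}
  \end{equation}
  If $d' > 0$, let $J := \lceil d/d'\rceil \geq 1$. If $d' = 0$, let $J$
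  be the order of~$z$ on the orbit; then $\Sigma_{jJ} f = j\cdot\Sigma_J f$
  is bounded in~$j$, and so $\Sigma_J f = 0$. In both cases we put
  \[ \eta_i := \frac1J \cdot \Sigma_J f, \qquad
     \alpha_i := \frac1J \cdot \sum_{j=0}^{J-1} \Sigma_j f .
  \]
  The identity in~\eqref{eq:decomp} follows from
  $\nabla_z \Sigma_j f = f \circ z^j - f$, and the estimates follow
  from~\eqref{eq:sums}.

  \emph{Step~3: Using integrality.}
  Let $D := \langle h_0,h_1\rangle = \langle z,h\rangle$. This is an
  abelian subgroup of both~$D_0$ and~$D_1$. We define
  \begin{align*}
    \varphi &:= \av_D w_z, &
    v &:= \av_D |\eta_0| + \av_D |\eta_1|, \\
    \varphi_i &:= \av_{D_i} w_z, &
    u_i &:= 16 \cdot \av_D |\alpha_i| + 2 \cdot \av_D \bar e .
  \end{align*}
  The functions $\varphi$, $\varphi_i$, and~$v$ have finite support.
  Applying~$\av_D$ to~\eqref{eq:decomp} gives
  \begin{equation}\label{eq:phi}
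    \varphi - \varphi_i = \av_D \eta_i .
  \end{equation}
  For $j \geq 1$, the function~$f_j := \Sigma_j w_z$ is integer-valued,
  and $\av_D f_j = j\varphi$. We have
  $\av_D = \av_{h_0} \circ \av_{h_1}$, and $\av_{E_i} f_j$ is
  $h_i$-invariant. Hence
  \begin{align*}
    \dist(j\varphi,\Z)
    &\leq \av_D |f_j - \av_D f_j|
     \leq \sum_i \av_D |f_j - \av_{h_i} f_j| \\
    &\leq 2 \cdot \sum_i \av_D |f_j - \av_{E_i} f_j|
     \leq 2jv + 4 \cdot \sum_i \av_D |\alpha_i| ,
  \end{align*}
  where the last step uses~\eqref{eq:decomp}. At a point with
  $0 < |\varphi| \leq 1/2$, we choose~$j$ with
  $1/4 \leq j|\varphi| \leq 1/2$ and divide by~$j$. This gives
  $|\varphi| \leq 2v + (u_0+u_1)\cdot|\varphi|$. At a point with
  $|\varphi| > 1/2$, we have $u_0 \geq 1$ by~\eqref{eq:small}. So
  $|\varphi| \leq 2v + \sum_i \min(1,u_i)\cdot|\varphi|$ holds everywhere,
  and \eqref{eq:phi} yields
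  \begin{equation}\label{eq:pointwise}
    |\varphi| \leq 3v + u_0\cdot|\varphi_0| + u_1\cdot|\varphi_1| .
  \end{equation}

  \emph{Step~4: Summing over~$\Z^2$.}
  We define functions on~$X$ by
  \[ \Phi := \sum_p |\varphi|, \quad
     \Phi_i := \sum_p |\varphi_i|, \quad
     \bar v := \sum_p v, \quad
     \bar u_i := \frac1{\Phi_i}\cdot\sum_p u_i\cdot|\varphi_i| ,
  \]
  with $\bar u_i := 0$ where~$\Phi_i = 0$. By~\eqref{eq:phi} we have
  $\Phi_i \leq \Phi + \bar v$. So \eqref{eq:flux}
  and~\eqref{eq:pointwise} imply
  \begin{equation}\label{eq:final}
    1 - \av_D \bar e \leq \Phi
    \leq 3\bar v + (\bar u_0 + \bar u_1)\cdot(\Phi + \bar v).
  \end{equation}
  By~\eqref{eq:decomp}, the mean of~$\bar v$ over~$X$ is at
  most~$14\kappa\mu$. The weights~$|\varphi_i|/\Phi_i$ are
  $D_i$-invariant and sum to~$1$, so \eqref{eq:decomp} also gives
  $\av_{D_i} \bar u_i \leq (112\kappa+2)\cdot\av_{D_i}\bar e$. Hence there
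  is a point of~$X$ at which
  \[ \bar v + \bar u_0 + \bar u_1 + \av_D \bar e \leq (238\kappa+5)\cdot\mu .
  \]
  If the right hand side were at most~$1/10$, then \eqref{eq:final} would
  give both $\Phi \geq 9/10$ and $\Phi \leq 31/90$ at this point.
  Therefore $\mu > 1/(2380\kappa+50)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From cellular to singular norms}\label{sec:base}

Singular simplices can be arbitrarily large, so a lower bound on
cellular norms does not by itself control singular cycles. We will use
negative curvature to bridge this gap.

\begin{thm}[the base manifold]\label{thm:base}
  Let $K$ be a finite connected aspherical CW-complex of
  dimension~$d\geq 2$ with residually finite fundamental group, and let
  $m \geq 2d+1$. Then there are an oriented closed connected aspherical
  triangulated $m$-manifold~$B$ with residually finite fundamental
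  group~$\Gamma$, maps $\iota \colon K \longrightarrow B$ and
  $\rho \colon B \longrightarrow K$ with $\rho\circ\iota \simeq \id_K$,
  and a constant~$C$ such that
  \[ |\iota^*\alpha| \leq C \cdot \lone{\alpha \cap [B]}
  \]
  for all $\Gamma$-sets~$\Omega$, all $r \leq m-2$, and all
  $\alpha \in H^r(B;\Z[\Omega])$.
\end{thm}

The construction rests on the following known result. Its first two
parts are in~\cite[Section~4]{belegradek}, building on~\cite{CD,DJW}. The
third part is due to Lafont and Ruffoni, with an appendix by Groves and
Manning~\cite[Theorem~2]{LR}.

\begin{thm}[relative strict hyperbolisation]\label{thm:hyp}
  Let $N$ be an oriented compact connected PL manifold with non-empty
  connected boundary~$L$. Then there is an oriented compact connected PL
  manifold~$R$ with boundary~$L$ that has the following properties.
  \begin{enumerate}
    \item The identity of~$L$ extends to a map~$R \longrightarrow N$, and
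      $L$ is $\pi_1$-injective in~$R$.
    \item The space~$Y$ obtained from~$\widetilde R$ by coning off each
      boundary component is a $\mathrm{CAT}(-1)$ complex of hyperbolic
      simplices, in which the cone points are vertices. The
      group~$\pi_1(R)$ acts on~$Y$ by simplicial isometries, with finitely
      many orbits of simplices.
    \item If $\pi_1(L)$ is residually finite, then so is~$\pi_1(R)$.
  \end{enumerate}
\end{thm}

\emph{Straight simplices} in~$Y$ are defined inductively as geodesic
cones. They are Lipschitz, and they satisfy the usual volume
bound~\cite{gromov,yamaguchi}. Since $Y$ need not be locally compact, we
include the argument.

\begin{lem}[volume of straight simplices]\label{lem:vol}
  For $j \geq 2$, every straight $j$-simplex in~$Y$ has volume at
  most~$\pi$.
\end{lem}

\begin{proof}
  Consider the cone over a Lipschitz $(j-1)$-simplex~$\sigma$. Let $g$ be
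  the quadratic form that $\sigma$ induces almost everywhere on its
  domain, and let $\lambda$ be the distance from~$\sigma$ to the apex. We
  parametrise the cone by the domain of~$\sigma$ and the
  distance~$u \in [0,\lambda]$ from the apex. By the $\mathrm{CAT}(-1)$
  inequality, the quadratic form induced by the cone is almost everywhere
  at most
  \[ du^2 + \frac{\sinh^2 u}{\sinh^2 \lambda}\cdot(g - d\lambda^2).
  \]
  Integration over~$u$ shows that the volume of the cone is at most
  $1/(j-1)$ times the volume of~$g - d\lambda^2$, which in turn is at most
  the volume of~$\sigma$. So it suffices to treat the case~$j=2$, where
  $\sigma$ is a geodesic. With respect to arc length, $\lambda$ is convex
  and $\lambda'' \geq 1 - \lambda'^2$. Hence the area is at most
  $\int\sqrt{1-\lambda'^2} \leq \int d(\arcsin\lambda') \leq \pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
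  By Lemma~\ref{lem:uniform}, we may replace~$K$ by a homotopy equivalent
  simplicial complex of the same dimension. We embed~$K$ into~$\R^m$ and
  let $N$ be a regular neighbourhood, with boundary~$L$. By general
  position, the pair~$(N,L)$ is $d$-connected, the inclusion induces an
  isomorphism $\pi_1(L) \cong \pi_1(N)$, and $K \hookrightarrow N$ is
  homotopic to a map~$\iota \colon K \longrightarrow L$. With $R$ and~$Y$
  as in Theorem~\ref{thm:hyp}, we put
  \[ B := R \cup_L N .
  \]
  Then $\Gamma := \pi_1(B) = \pi_1(R)$ is residually finite, and the map
  $R \longrightarrow N$ extends to a retraction
  $B \longrightarrow N \simeq K$, which we call~$\rho$. Both
  $\widetilde B$ and~$Y$ arise from~$\widetilde R$ by attaching a
  contractible space to each boundary component. As $Y$ is contractible,
  $B$ is aspherical.

  Let $V \subset Y$ be the set of cone points, and let
  $Y_\Omega := \Omega \times_\Gamma Y$. Collapsing the lifts
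  of~$N$ to the cone points defines an equivariant
  map~$\widetilde B \longrightarrow Y$, and thus a
  map~$B_\Omega \longrightarrow Y_\Omega$. Let $c$ be a singular cycle
  in~$B_\Omega$ that represents~$\alpha \cap [B]$. Its dimension is
  $m - r \geq 2$. Straightening in~$Y$ is equivariant and equivariantly
  chain homotopic to the identity. So, by Lemma~\ref{lem:vol}, the image
  of~$c$ in~$Y_\Omega$ is homologous to an integral Lipschitz cycle of
  volume at most~$\pi\cdot\lone c$.

  We compose this cycle with a fixed equivariant Lipschitz map that
  radially collapses a small ball around each cone point. Afterwards it
  lies in a finite subcomplex of~$Y_\Omega$. By the deformation theorem of
  Federer and Fleming~\cite{FF}\cite[Section~10.3]{epstein}, an integral
  Lipschitz cycle is homologous to a simplicial cycle whose $\ell^1$-norm
  is at most a constant times the volume. The constant depends only on
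  the finitely many shapes of simplices, because the cycle is pushed out
  of one simplex at a time. We obtain a simplicial cycle~$c'$
  in~$Y_\Omega$ that is homologous to the image of~$c$ and satisfies
  $\lone{c'} \leq C' \cdot \lone c$, with $C'$ independent of $\Omega$
  and~$c$.

  The simplicial chain complex~$C_*(Y,V)$ is finitely generated and free
  over~$\Z\Gamma$, and it is chain equivalent
  to~$C_*(\widetilde R,\partial\widetilde R)$. Poincar\'e--Lefschetz
  duality for~$R$, followed by~$\iota^*$, therefore gives a
  $\Z\Gamma$-chain map
  \[ C_*(Y,V) \longrightarrow C^{m-*}(K;\Z\Gamma)
  \]
  between finitely generated free complexes. As in the proof of
  Lemma~\ref{lem:uniform}, the induced map with coefficients
  in~$\Z[\Omega]$ is bounded independently of~$\Omega$. The image
  of~$\alpha\cap[B]$ in
  $H_{m-r}(B,N;\Z[\Omega]) \cong H_{m-r}(R,L;\Z[\Omega])$ is dual
  to~$\pm\alpha|_R$. So $c'$ is mapped to a cocycle that
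  represents~$\pm\iota^*\alpha$, and the estimate follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fibre products of mapping tori}\label{sec:bundles}

We now construct bundles whose simplicial volumes are governed by the
Thom class on the base.

\begin{setup}\label{set:bundles}
  Let $B$ be an oriented closed connected aspherical triangulated
  $m$-manifold with residually finite fundamental group~$\Gamma$, and let
  $\beta \colon B \longrightarrow T^r$ be a map. We fix an oriented closed
  hyperbolic $3$-manifold~$W$ that fibres over the circle with connected
  fibre~$\Sigma$. For $k \geq 1$, let $W_k$ be the product of $r$~copies
  of the $k$-fold cyclic covering of~$W$. It fibres
  over~$T_k := \R^r/k\Z^r$. Composing with division by~$k$, we obtain a
  bundle~$\tau_k \colon W_k \longrightarrow T^r$ with fibre~$\Sigma^r$. We
  define
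  \[ M_k := \bigl\{ (x,y) \in B \times W_k \bigm| \beta(x) = \tau_k(y) \bigr\}.
  \]
\end{setup}

The space~$M_k$ is an oriented $\Sigma^r$-bundle over~$B$, and hence an
oriented closed connected aspherical manifold of dimension~$m+2r$. With
$\Delta := \pi_1(\Sigma)^r$, we have
$\pi_1(W_k) = \Delta \rtimes \Z^r$ and
$\pi_1(M_k) = \Delta \rtimes \Gamma$, where $\Gamma$ acts
through~$\beta_*$. Since $\Delta$ is finitely generated, every finite
index subgroup of~$\pi_1(M_k)$ contains one of the form
\begin{equation}\label{eq:cofinal}
  (\Delta_1 \times\dots\times \Delta_r) \rtimes \Gamma',
\end{equation}
with $\Delta_i < \pi_1(\Sigma)$ characteristic of finite index and
$\Gamma' < \Gamma$ of finite index. The subgroups~\eqref{eq:cofinal} have
trivial intersection, so $\pi_1(M_k)$ is residually finite.

\subsection{The upper bound}

\begin{prop}[integral foliated simplicial volume of the bundles]
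  \label{prop:upper}
  In the situation of Setup~\ref{set:bundles}, there is a constant~$C$
  with
  \[ \limsup_{k\to\infty} \frac{\ifsv{M_k}}{k^r} \leq C \cdot \csfol(B,\beta).
  \]
\end{prop}

\begin{proof}
  Let $X$ be a standard $\Gamma$-space. The fundamental groups of
  $B \times T^r$, $B \times W_k$, and~$M_k$ act on~$X$ through their
  projections to~$\Gamma$. Let $\varepsilon$ be a cellular cocycle on~$B$
  that represents~$\theta^X_\beta$.

  We give $T^r$ the product cell structure with one vertex, and we
  consider the map $\psi \colon B \times T^r \longrightarrow T^r$ with
  $\psi(x,y) = \beta(x) - y$. The class~$\theta^X_\psi$ restricts
  to~$\theta^X_\beta$ on~$B \times\{0\}$. Since cochains can be extended
  from subcomplexes, it has a representative~$\Theta$ whose restriction
  to~$B\times\{0\}$ is exactly~$\varepsilon$.

  The torus~$T_k$ is cellulated by unit cubes. Division by~$k$ is
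  homotopic to a cellular map~$\lambda_k \colon T_k \longrightarrow T^r$
  that collapses all edges but one in each circle factor. Each $j$-cell
  of~$T^r$ is the homeomorphic image of $k^{r-j}$~cells of~$T_k$, and all
  other cells of~$T_k$ drop in dimension. Hence
  \[ \lone{(\id_B \times \lambda_k)^*\Theta}
     \leq k^r \cdot \lone\varepsilon + k^{r-1}\cdot\lone\Theta .
  \]
  Let $\psi_k \colon B \times W_k \longrightarrow T^r$ be given by
  $\psi_k(x,y) = \beta(x) - \tau_k(y)$. The map
  $B \times W_k \longrightarrow B \times T_k$ is the lift of
  $B \times W_1 \longrightarrow B \times T^r$ to a finite covering. So
  Lemma~\ref{lem:uniform} provides a constant~$C$, independent of $k$,
  $X$, and~$\varepsilon$, with
  \begin{equation}\label{eq:upper}
    \lone{\theta^X_{\psi_k} \cap [B \times W_k]}
    \leq C \cdot \bigl(k^r\cdot\lone\varepsilon + k^{r-1}\cdot\lone\Theta\bigr).
  \end{equation}

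  The suspension flows of the $r$~factors define an $\R^r$-action
  on~$W_k$ that covers the translation action on~$T^r$. This action
  identifies the $\Z^r$-covering of~$B \times W_k$ given by~$\psi_k$
  with~$M_k \times \R^r$, in such a way that $\psi_k$ lifts to the
  projection onto~$\R^r$. The module~$A^X_{\psi_k}$ is induced from the
  $\pi_1(M_k)$-module~$L^\infty(X,\Z)$. Thus we have an isometric
  isomorphism of singular chain complexes
  \[ C_*(B \times W_k; A^X_{\psi_k}) \cong
     C_*\bigl(M_k \times \R^r; L^\infty(X,\Z)\bigr),
  \]
  and $\theta^X_{\psi_k} \cap [B \times W_k]$ corresponds to the image
  of~$\pm[M_k \times\{0\}]$. Projecting to~$M_k$ shows that
  $\ifsv{M_k}^X$ is at most the left hand side of~\eqref{eq:upper}. We
  divide by~$k^r$, let $k \to \infty$, and then take the infimum over
  $\varepsilon$ and~$X$.
\end{proof}

\subsection{The lower bound}

\begin{prop}[stable integral simplicial volume of the bundles]
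  \label{prop:lower}
  In the situation of Setup~\ref{set:bundles}, all $k \geq 1$ satisfy
  \[ \stisv{M_k} \geq k^r \cdot \sv W^r \cdot
     \inf_{\Gamma'} \lone{\theta^{\Gamma/\Gamma'}_\beta \cap [B]},
  \]
  where $\Gamma'$ ranges over the finite index subgroups of~$\Gamma$.
\end{prop}

\begin{proof}
  It suffices to consider the coverings~$M'$ of~$M_k$ associated with the
  subgroups~\eqref{eq:cofinal}. Let $B'$ be the covering of~$B$ given
  by~$\Gamma'$. Let $N_i = \Hyp^3/\Pi_i$ be the covering of the $i$-th
  factor of~$W_k$ given by~$\Pi_i := \Delta_i \rtimes \Z$, and let
  $\chi_i \colon \Pi_i \longrightarrow \Z$ be the projection. Then $M'$ is
  the fibre product of $B'$ and $N := N_1 \times\dots\times N_r$
  over~$T^r$; we denote the projections by $p$ and~$q$. If
  $d := [\Delta : \Delta_1\times\dots\times\Delta_r]$, then $M'$ has
  degree~$d\cdot[\Gamma:\Gamma']$ over~$M_k$. By the theorem of Gromov and
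  Thurston~\cite{gromov},
  \[ \prod_{i=1}^r \frac{\vol(N_i)}{v_3} = d \cdot k^r \cdot \sv W^r ,
  \]
  where $v_3$ is the supremum of the volumes of geodesic simplices
  in~$\Hyp^3$.

  We straighten the singular simplices of~$\Hyp^3$ equivariantly into
  geodesic simplices with vertices in a fixed $\Pi_i$-orbit. Almost every
  $y \in \Hyp^3$ avoids all triangles spanned by this orbit. For such~$y$
  and a singular $3$-simplex~$\sigma$, let
  \[ u_{i,y}(\sigma) := \sum_\gamma \pm[\chi_i(\gamma)] \in \Z[\Z].
  \]
  The sum is over all $\gamma \in \Pi_i$ for which $\gamma y$ lies in the
  straightening of~$\sigma$, and the sign is the orientation of this
  straightening. Then $u_{i,y}$ is an equivariant cocycle. Its
  augmentation takes the value~$1$ on~$[N_i]$, so it represents a
  generator of~$H^3(N_i;\Z[\Z]) \cong \Z$. If $y$ is uniformly
  distributed in a fundamental domain of~$\Pi_i$, then the expected
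  $\ell^1$-norm of~$u_{i,y}(\sigma)$ is at most~$v_3/\vol(N_i)$.

  We choose $y_1,\dots,y_r$ independently in this way and put
  $u := u_{1,y_1} \times\dots\times u_{r,y_r}$. This cocycle represents a
  generator of~$H^{3r}(N;\Z[\Z^r])$. Let $c$ be an integral fundamental
  cycle of~$M'$. By independence, some choice of the~$y_i$ satisfies
  \begin{equation}\label{eq:lower}
    \lone{p_*(q^*u \cap c)} \leq \frac{\lone c}{d\cdot k^r\cdot\sv W^r}.
  \end{equation}

  It remains to identify the class of~$p_*(q^*u \cap c)$. Let $\Sigma'$ be
  the fibre of~$N \longrightarrow T^r$, and let
  $\widehat\beta \colon \widehat B \longrightarrow \R^r$ be the lift
  of~$\beta$ to the $\Z^r$-covering of~$B'$. The $\Z^r$-coverings of $N$
  and~$M'$ are $\R^r \times \Sigma'$ and $\widehat B \times \Sigma'$, and
  $q$ lifts to~$\widehat\beta \times \id$. The class of~$u$ generates
  $H^{3r}_c(\R^r \times \Sigma')$, so up to sign it is the product
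  of~$\theta$ with the dual of a point in~$\Sigma'$. Hence
  $p_*(q^*u \cap c)$ represents $\pm\beta^*\theta \cap [B']$. The singular
  norm of this class is
  $[\Gamma:\Gamma']\cdot\lone{\theta^{\Gamma/\Gamma'}_\beta \cap [B]}$.
  Now \eqref{eq:lower} gives
  \[ \frac{\lone c}{d\cdot[\Gamma:\Gamma']}
     \geq k^r \cdot \sv W^r \cdot \lone{\theta^{\Gamma/\Gamma'}_\beta \cap [B]} .
     \qedhere
  \]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Integral foliated versus stable integral simplicial volume}
\label{sec:proofs}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:realise}]
  Let $m := n - 2r$. Then $m \geq 2d+1$ and $r \leq m-2$. We take $B$,
  $\iota$, and~$\rho$ from Theorem~\ref{thm:base}, and we let
  $(M_k)_{k \geq 1}$ be the manifolds of Setup~\ref{set:bundles} for the
  map~$\beta\circ\rho \colon B \longrightarrow T^r$. They are aspherical
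  $n$-manifolds with residually finite fundamental groups.

  Every standard $\pi_1(K)$-space is a standard $\pi_1(B)$-space
  through~$\rho$. So Remark~\ref{rem:mono} bounds
  $\csfol(B,\beta\circ\rho)$ by a constant multiple of~$\csfol(K,\beta)$,
  and Proposition~\ref{prop:upper} gives the first estimate.

  Every finite $\pi_1(B)$-set~$X$ is a finite $\pi_1(K)$-set
  through~$\iota$, and
  $\iota^*\theta^X_{\beta\circ\rho} = \theta^X_\beta$. The
  module~$A^X_{\beta\circ\rho}$ is $\Z[X \times \Z^r]$ with the norm
  scaled by~$1/|X|$. So Theorem~\ref{thm:base} yields
  \[ \csfin(K,\beta) \leq \cs(K,\beta)^X
     \leq C \cdot \lone{\theta^X_{\beta\circ\rho} \cap [B]}
  \]
  with $C$ independent of~$X$. Since $\sv W > 0$, the second estimate
  follows from Proposition~\ref{prop:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
  We apply Theorem~\ref{thm:realise} to the pair~$(K,\beta)$ of
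  Theorem~\ref{thm:gap}. Here $d=5$ and $r=3$, so every
  $n \geq 2d+2r+1 = 17$ is allowed. We obtain
  \[ \limsup_{k\to\infty}\frac{\ifsv{M_k}}{k^3} \leq C\cdot\csfol(K,\beta) = 0,
     \qquad
     \inf_{k\geq1}\frac{\stisv{M_k}}{k^3} \geq \frac{\csfin(K,\beta)}C > 0 .
     \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:profinite}]
  The profinite completion satisfies
  $\ifsv M^{\widehat\Gamma} = \stisv M$~\cite[Remark~6.7]{LP}, and
  $\sv M \leq \ifsv M$ always holds. So we can take $M := M_k$ from
  Theorem~\ref{mainthm} for any sufficiently large~$k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
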